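\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbf R}}
\newcommand{\HH}{{\mathbf H}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\fD}{\mathfrak D}
\newcommand{\jz}{\langle z\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Self-similar blow up in the 3D Euler equation]{Infinitely many self-similar blow up rates in the 3D Euler equation with smooth data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Luo and Hou proposed that smooth solutions of the 3D Euler equation can blow up in a self-similar way at a hyperbolic point on a solid wall. The known proof is computer assisted and yields one blow up rate. We construct infinitely many singularities of this kind by hand. In any smooth helical pipe whose wall contains its axis, and for every large integer $K$, there is a smooth unforced Euler flow whose vorticity grows like $(T-t)^{-K-2}$. The flow is asymptotically self-similar with a $C^\infty$ profile, and its velocity leaves $C^\alpha$ for every $\alpha>2K^{-1/3}$. The profile solves the 2D Boussinesq system with gravity $(T-t)^K$. This fading gravity is produced by the twist of the wall and the motion of the fluid itself.
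\end{abstract}

\maketitle

\section{Introduction}

The 3D Euler equation
\begin{equation}\label{euler}
\partial_t\mathbf u+(\mathbf u\cdot\nabla)\mathbf u+\nabla p=0,\qquad \dv\mathbf u=0
\end{equation}
is now known to form singularities from smooth data in two different ways. One is a cascade of infinitely many oscillatory layers. This method goes back to C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}, and has recently given unforced blow up without boundary \cite{OAI,ABC,SWZ}. The other is a self-similar collapse at a hyperbolic point on a wall. It was found numerically by Luo and Hou \cite{LH}, and it is the subject of this paper.

Near the singular point, the Hou--Luo flow is governed by the 2D Boussinesq system
\begin{equation}\label{bouss}
\partial_t\omega+u\cdot\nabla\omega=G(t)\,\partial_x\rho,\qquad \partial_t\rho+u\cdot\nabla\rho=0,\qquad u=\nabla^\perp\Delta^{-1}\omega,
\end{equation}
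with constant gravity $G\equiv1$. It is set in the half-plane $\HH=\{z=(x,y):y>0\}$, with $\nabla^\perp=(\partial_y,-\partial_x)$ and the Dirichlet Laplacian. For $\rho=0$, Kiselev and \v Sver\'ak \cite{KS} showed that the velocity near the hyperbolic point is a pure strain, collected from all larger scales, plus an error of the size of the vorticity. Blow up was then proved in one-dimensional models \cite{CKY,CHKLSY}, and by Kiselev and Tan \cite{KT} in an incompressible two-dimensional model which keeps only this strain and replaces $\partial_x\rho$ by $\rho/x$. Three obstacles on the way to the true equations are singled out in \cite{KT}: the two-dimensional geometry, the indefinite sign of $\partial_x\rho$, and the loss of control of the error in the Biot--Savart law once the vorticity grows.

These obstacles have been overcome analytically for $C^{1,\alpha}$ velocities \cite{E,CH0,Chen,SWZZ} (with light computer assistance in \cite{Chen}) and in domains with corners \cite{EJ}. For smooth data and a smooth wall, Chen and Hou \cite{CH1,CH2} proved nearly self-similar blow up by a large computer assisted argument. Further, unstable, smooth profiles have been found numerically \cite{Wang}. Proofs without a computer are available for the one-dimensional Hou--Luo model \cite{HQWW,HL}. To our knowledge, no self-similar singularity of \eqref{euler} with smooth data in a smooth domain has been constructed analytically, and it was not known whether there is more than one.

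Our goal is to construct infinitely many. The starting point is that \eqref{bouss} acquires a large parameter if gravity fades at the blow up time. Put $\tau=T-t$ and $G=\tau^K$. Then $\omega=\tau^{-1}\Omega(z/\tau^\Lambda)$, $\rho=\tau^\kappa\Theta(z/\tau^\Lambda)$ solves \eqref{bouss} if $\Lambda=K+2+\kappa$ and
\begin{equation}\label{profile}
\Omega+(\Lambda z+U)\cdot\nabla\Omega=\partial_x\Theta,\qquad(\Lambda z+U)\cdot\nabla\Theta=\kappa\Theta,\qquad U=\nabla^\perp\Delta^{-1}\Omega .
\end{equation}
For large $K$ the strain dominates the vorticity, as in \cite{KS,KT}, although the solution is smooth.

\begin{theorem}\label{thmA}
There is $K_0$ such that for every $K\ge K_0$ there exist $\kappa\in[2,2K^{2/3}]$ and a solution $\Omega,\Theta\in C^\infty(\overline\HH)$ of \eqref{profile} with $\Lambda=K+2+\kappa$. Here $\Omega$ is odd and $\Theta$ is even in $x$, $\nabla\Theta(0)=0$, $\partial_x^2\Theta(0)>0$, and
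\begin{equation}\label{outgoing}
\nabla U(0)=\left(\Lambda-\tfrac\kappa2\right)\diag(-1,1),\qquad(\Lambda z+U)\cdot z\ge\tfrac\kappa4|z|^2 .
\end{equation}
For all $j\ge0$ and $\varepsilon'>0$,
\begin{equation}\label{decay}
|\nabla^j\Omega|+\jz^{-1}|\nabla^jU|\le C\jz^{-j-\frac1\Lambda+\varepsilon'},\qquad|\nabla^j\Theta|\le C\jz^{-j+\frac\kappa\Lambda+\varepsilon'}.
\end{equation}
\end{theorem}

A prescribed $G(t)$ is an external agent, but the Euler equation can manufacture it. Let $D\subset\R^2$ be any smooth bounded simply connected domain with $0\in\partial D$, for instance a disk. With $R_\varphi$ the rotation by the angle $\varphi$, consider the periodic pipe
\[
\mathcal P=\{(R_{x_3}x,x_3):\ x\in D,\ x_3\in\R/2\pi\mathbf Z\}.
\]
Its wall contains the $x_3$ axis, and we impose the no penetration condition. A helically symmetric flow in $\mathcal P$ is described by two functions on $D$, a vorticity $\omega$ and a transported swirl $\Gamma$; see \eqref{hel} below. Such flows are globally regular if $\Gamma=0$ \cite{Dut}. If a hyperbolic point $x_*(t)$ slides along the twisted wall near the axis, the swirl feels a gravity $2\dot x_*(t)$ normal to the wall. We will arrange for the surrounding flow to bring this point to rest on the axis at time $T$, with $\dot x_*$ vanishing to order $K$.

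\begin{theorem}\label{thmB}
For every such $D$ and every integer $K\ge K_0$, there exist $T>0$ and a helically symmetric solution $\mathbf u\in C^\infty(\overline{\mathcal P}\times[0,T))$ of \eqref{euler} with the following properties as $\tau=T-t\to0$.
\begin{enumerate}
\item[(i)] $\tau^{K+2}\|\curl\mathbf u(t)\|_{L^\infty}$ has a finite positive limit. The vorticity remains bounded outside every neighborhood of the axis.
\item[(ii)] There are $g>0$ and a wall trajectory $x_*(t)\to0$ such that, in coordinates which flatten $\partial D$ near $0$,
\[
\tau\,\omega(x_*+\tau^\Lambda z,t)\to\Omega(z),\qquad g\,\tau^{K+2}(\nabla\Gamma)(x_*+\tau^\Lambda z,t)\to\nabla\Theta(z)
\]
uniformly in $z$, where $(\Omega,\Theta)$ is the profile of Theorem~\ref{thmA}.
\item[(iii)] $\|\mathbf u(t)\|_{C^\alpha}\to\infty$ for every $\alpha>\kappa/\Lambda$, in particular for $\alpha>2K^{-1/3}$.
\end{enumerate}
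\end{theorem}

Thus one fixed smooth domain carries infinitely many self-similar singularities, with quantized and arbitrarily fast rates. The theorems do not cover $K=0$, so they neither recover the profile of \cite{CH1} nor give the constant gravity profiles of \cite{Wang}. Our solutions are selected by a finite dimensional shooting argument, and we make no claim of stability.

Several tools are borrowed. Lemma~\ref{key} combines the key lemma of \cite{KS} with the tangential regularity used for vortex patches \cite{Che,BC}. Schauder's theorem was applied to profile equations in \cite{HQWW}, on a set defined by convexity properties, and in \cite{SWZZ}. The passage from a profile to a solution by a compact perturbation and Brouwer's theorem follows the scheme of \cite{MRRS}, with weights adapted to an outgoing flow as in \cite{CCSV}. The new ingredients are the use of fading gravity as a large parameter and its realization by an unforced Euler flow.

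In Section~\ref{prelims} we derive the helical system and collect estimates for the Biot--Savart law. Section~\ref{secprofile} proves Theorem~\ref{thmA}, and Section~\ref{blowup} proves Theorem~\ref{thmB}.

\section{Preliminaries}\label{prelims}

We first recall the equations of helical flow, see \cite{Dri}. In the coordinates $(x,x_3)\mapsto(R_{x_3}x,x_3)$ the Euclidean metric is $|dx+ix\,dx_3|^2+dx_3^2$, where $ix=(-x_2,x_1)$. A field is helical if its components in these coordinates do not depend on $x_3$. Let $v$ be its first two components, and let $\Gamma$ be its inner product with the Killing field $\partial_3$. Put
\[
H=(1+|x|^2)^{-1},\qquad\beta=2H^2,\qquad\vartheta=dx_3+H\,ix\cdot dx,\qquad dS=dx_1\wedge dx_2 ,
\]
so that $d\vartheta=\beta\,dS$. The one-form dual to $\mathbf u$ is $\mathbf u^\flat=\alpha+\Gamma\vartheta$, with $\alpha=(v-H(ix\cdot v)\,ix)\cdot dx$, and $\vartheta(\mathbf u)=H\Gamma$. Defining $\omega$ by $d\alpha=-\omega\,dS$, we have
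\begin{equation}\label{twoform}
d\mathbf u^\flat=(\beta\Gamma-\omega)\,dS+d\Gamma\wedge\vartheta .
\end{equation}
The Euler equation says that $\partial_t\mathbf u^\flat+\iota_{\mathbf u}d\mathbf u^\flat$ is the differential of a function of $x$ and $t$. Its $\vartheta$ component is a transport equation for $\Gamma$. The remaining part says that $\partial_t\alpha+(\beta\Gamma-\omega)\iota_vdS-H\Gamma\,d\Gamma$ is exact. With $\{f,h\}=\partial_1f\partial_2h-\partial_2f\partial_1h$ and $A=I-Hx\otimes x$, we arrive at
\begin{equation}\label{hel}
\begin{gathered}
\partial_t\omega+v\cdot\nabla\omega=v\cdot\nabla(\beta\Gamma)+\Gamma\{\Gamma,H\},\qquad\partial_t\Gamma+v\cdot\nabla\Gamma=0,\\
v=\nabla^\perp\psi,\qquad\dv(A\nabla\psi)=\omega,\qquad\psi|_{\partial D}=0 .
\end{gathered}
\end{equation}
Any smooth pair $(\omega,\Gamma)$ defines smooth helical initial data. By the classical local theory \cite{Tem,Fer}, the solution is unique, hence helical. It depends continuously on the data, and it stays smooth as long as its vorticity is bounded.

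After a rotation and an area preserving change of variables $x_2\mapsto x_2-\phi(x_1)$ with $\phi(0)=\phi'(0)=0$, we may assume that $D$ coincides with $\HH$ in a ball $B_{4d}$. The system \eqref{hel} keeps its form, with new smooth coefficients and with $A$ elliptic. All we will use about them is
\begin{equation}\label{coef}
A(0)=I,\qquad\beta(0)=2,\qquad\nabla H(0)=0 .
\end{equation}

Next we introduce weighted spaces on $\HH$, with norms
\[
\|f\|_{S^\gamma_k}^2=\sum_{j\le k}\int_\HH\jz^{2(j-\gamma-1)}|\nabla^jf|^2\,dz .
\]
Elements of $S_k^\gamma$ satisfy $|\nabla^jf|\le C\jz^{\gamma-j}$ for $j\le k-2$, and $S_k^\gamma\cdot S_k^{\gamma'}\subset S_k^{\gamma+\gamma'}$ for $k\ge2$. Let $\cU\omega$ be the velocity $\nabla^\perp\Delta^{-1}\omega$ minus its value at the origin, the subtraction being made in the kernel. This kernel is $O(|z||z'|^{-2})$ for $|z'|\ge2|z|$, and $O(|z-z'|^{-1}+|z'|^{-1})$ otherwise. Schur's test over dyadic annuli and local elliptic regularity give
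\begin{equation}\label{BS}
\|\cU\omega\|_{S_{k+1}^{1-\gamma}}\le C\|\omega\|_{S_k^{-\gamma}},\qquad0<\gamma<1,\quad k\ge2 .
\end{equation}

For the profile it is convenient to subtract the strain at the origin as well. Write $r=|z|$, $m=\min(r,1)$, and let $Q$ be the first quadrant, with $z$ viewed as a complex number. If $\omega$ is odd in $x$ and $|\omega|\le Cm$, set
\[
\psi(z)=\int_Q\left(\frac1{2\pi}\log\left|\frac{z^2-z'^2}{z^2-\bar z'^2}\right|+\frac4\pi\,xy\,\frac{x'y'}{r'^4}\right)\omega(z')\,dz',\qquad b(r)=\frac4\pi\int_{Q\cap B_r}\frac{x'y'}{r'^4}\,\omega\,dz',
\]
and $u=u[\omega]=\nabla^\perp\psi$. Then $\Delta\psi=\omega$, $\psi$ vanishes on both axes, and $\nabla u(0)=0$. If $\omega$ decays like a power, then $\cU\omega=u-b(\infty)(x,-y)$. On the wall,
\begin{equation}\label{wall}
\frac{u_1(x,0)}x=\frac4\pi\int_Q\left(\frac1{r'^4}-\frac1{|x^2-z'^2|^2}\right)x'y'\,\omega(z')\,dz' .
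\end{equation}
The kernel here is $O(x^2r'^{-4})$ for $r'\ge2x$ and is integrable near $z'=x$. Hence
\begin{equation}\label{wallbounds}
\left|\frac{u_1(x,0)}x-b(x)\right|\le C\sup|\omega|,\qquad\left|\frac{u_1(x,0)}x\right|\le C_0\,x\sup\frac{|\omega|}r
\end{equation}
with absolute constants.

The next lemma controls the error in the Kiselev--\v Sver\'ak formula at the level of gradients. It needs a derivative of $\omega$ in one direction only, and the profile equation will supply that derivative.

\begin{lemma}\label{key}
Let $e(r)=\min(r,r^{-\alpha})$ with $0\le\alpha\le\frac12$, and let $L\ge2$. Let $V$ be a smooth field on $\overline\HH$, tangent to the wall, with $|V|\ge r/2$ and $|\nabla V|\le3L$. If $\omega$ is smooth, odd in $x$, $|\omega|\le e$ and $|V\cdot\nabla\omega|\le Le$, then
\[
|\nabla u-b(r)\diag(1,-1)|\le Ce(r)\log L .
\]
\end{lemma}

\begin{proof}
Extend $\omega$ oddly and $V$ by reflection across the wall. Then $\psi$ is the Newtonian potential of $\omega$, with the Taylor polynomial of degree two at $z=0$ removed from the kernel. Fix $z_0$ off the wall, put $h=r_0/(20L)$, and let $\omega_0$ be a smooth localization of $\omega$ to $B_{2h}(z_0)$ which equals $\omega$ in $B_h(z_0)$.

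Consider first everything except the Newtonian potential of $\omega_0$. The region $r'\le r_0/2$ contributes $b(r_0)\diag(1,-1)+O(e(r_0))$ to $\nabla u(z_0)$, the main term coming from the Taylor polynomial. The region $r_0/2\le r'\le2r_0$ contributes $O(e(r_0)\log L)$. In the remaining region the kernel, symmetrized under $z'\mapsto-z'$, is $O(r_0^2r'^{-4})$, and this gives $O(e(r_0))$.

Now let $\psi_0$ be the Newtonian potential of $\omega_0$, and put $Y=V/|V(z_0)|$, $n=Y(z_0)$. We have $|Y-n|\le|z-z_0|/h$ and $|\dv(Y\omega_0)|\le Ce(r_0)/h$. There is no singular term on the wall, since $Y$ is tangent to it. From
$\partial_n\omega_0=\dv(Y\omega_0)+\dv((n-Y)\omega_0)$ we get
\[
|\partial_n\nabla\psi_0(z_0)|\le C\int_{B_{2h}(z_0)}\frac{e(r_0)}{h\,|z-z_0|}\,dz\le Ce(r_0).
\]
The remaining second derivative is determined by $\Delta\psi_0=\omega_0$.
\end{proof}

\section{The self-similar profile}\label{secprofile}

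In this section $C$ and $c$ are absolute constants, and $o(1)$ refers to $K\to\infty$. Put $\ell=\log K$ and
\[
\nu\in I=[K^{-2/3},\ell^{-1/2}],\qquad L=L(\nu)=\nu(K+2)+2\in[K^{1/3},K].
\]
We look for $\nu$, $\omega$ and $a=x+O(r^2)$ such that, with $\rho=a^2/2$,
\begin{gather}
V=(x,(2L-1)y)+u[\omega],\qquad V\cdot\nabla a=a,\label{Va}\\
V\cdot\nabla\omega+\nu\omega=(1+\nu)\partial_x\rho,\qquad b(\infty)=L-1 .\label{omeq}
\end{gather}
The last condition means $V=Lz+\cU\omega$. A solution therefore gives a solution of \eqref{profile} through
\begin{equation}\label{dictionary}
\Lambda=L/\nu,\qquad\kappa=2/\nu,\qquad\Omega=\omega/\nu,\qquad\Theta=(1+\nu)\rho/\nu^2 .
\end{equation}

Since $L$ is large, particles leave the wall very quickly, and almost all vorticity is created on the wall. We study this limit first. If $V_1(x,0)=x\lambda(x)$ with $\lambda=1+O(x)$, then on the wall $a=a_\lambda$, and for $\nu=0$ the vorticity is $\int_0^xp_\lambda$, where
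\[
a_\lambda(x)=x\exp\int_0^x\left(\frac1{\lambda(s)}-1\right)\frac{ds}s,\qquad p_\lambda=\left(\frac{a_\lambda}{x\lambda}\right)^2 .
\]
Let $\cW$ be the set of concave nondecreasing functions $W$ on $[0,\infty)$ with
\[
0\le W(x)\le\min(x,M_0),\qquad W(1)\ge c_0 .
\]
For $W\in\cW$, let $\lambda_W-1$ be the right side of \eqref{wall} with $\omega=W(x')$.

\begin{lemma}\label{oned}
One can choose absolute constants $c_0\in(0,\frac12)$ and $M_0,X\ge1$ so that the following holds for all small $\delta>0$ and all $W\in\cW$. First, $\lambda_W\ge1$, and $\lambda_W\ge10$ on $[X,\infty)$. Second, suppose that $|\lambda-\lambda_W|\le C_0\delta x$ and that $\lambda\ge8$ on $[X,\infty)$. Then
\[
\lambda\ge\tfrac34,\qquad a_\lambda\le C\min(x,x^{1/8}),\qquad\int_0^xp_\lambda\le M_0\min(x,1),\qquad\int_0^1p_\lambda\ge\tfrac32c_0,
\]
and there is $W^*\in\cW$ with $\left|\int_0^xp_\lambda-W^*(x)\right|\le\delta x/2$ for all $x$.
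\end{lemma}

\begin{proof}
Write $W=\int\min(x,t)\,d\mu(t)$, where $\mu=-W''\ge0$ has mass at most one. Integrating \eqref{wall} in $y'$ and then by parts gives $\partial_xu_1(x,0)=\frac1\pi\int_0^\infty W'(s)\log|1-x^2/s^2|\,ds$. Hence
\[
\lambda_W(x)=1+\int t\,\varphi(x/t)\,d\mu(t),\qquad\varphi(\xi)=\frac1{\pi\xi}\int_0^\xi(\xi-s)\log\left|\frac{1+s}{1-s}\right|ds .
\]
The function $\varphi$ is increasing, and $c\min(\xi^2,\log(2+\xi))\le\varphi(\xi)\le C\xi$. So $\lambda_W$ is increasing and $1\le\lambda_W\le1+Cx$. It follows that $p_W:=p_{\lambda_W}$ is decreasing and $(1+Cx)^{-4}\le p_W\le1$. We fix $c_0$ so that this lower bound forces $\int_0^1p_W\ge2c_0$.

Since $\int t\,d\mu\le M_0$ and $W(1)\ge c_0$, we have
\begin{equation}\label{mass}
\int_{t\le2M_0/c_0}\min(t,1)\,d\mu\ge c_0/2 .
\end{equation}
Take $M_0=16C_1^2$ and $X=C_1\sqrt{M_0}=M_0/4$. Treating $t\le\sqrt X$ and $t\ge\sqrt X$ separately, we find $t\varphi(X/t)\ge c\min(t,1)\min(\log X,c_0C_1^2)$ for $t\le2M_0/c_0$. We fix $C_1$ so large that $\lambda_W(X)\ge10$. Then $\int_0^\infty p_W\le2X=M_0/2$. By \eqref{mass}, $\lambda_W-1$ and $-p_W'$ are also bounded below by positive constants on each compact subset of $(0,\infty)$, uniformly in $W$.

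For small $\delta$ we have $\lambda\ge3/4$, $p_\lambda\le2$ on $[0,X]$, and $p_\lambda\le(X/x)^{7/4}/32$ on $[X,\infty)$. This gives the upper bounds in the statement. Moreover $|\log(p_\lambda/p_W)|\le C\delta x$, so $E(x)=\int_0^x(p_\lambda-p_W)$ satisfies
\[
|E'|\le C\delta\,x\langle x\rangle^{-3/2},\qquad|E|\le C\delta\min(x^2,\sqrt x).
\]
In particular $\int_0^1p_\lambda\ge\frac32c_0$. Cutting off and mollifying $E$, we find an absolute constant $h>0$ and a function $\tilde E$ supported in $[h,1/h]$ with $|E-\tilde E|\le\delta x/2$ and $\|\tilde E\|_{C^2}\le C_h\delta$. For small $\delta$, the function $W^*=\int_0^xp_W+\tilde E$ is still concave, and it belongs to $\cW$.
\end{proof}

Put $M=3M_0$, and choose $c_1>0$ so that $\frac4\pi c_0\int_{Q\cap B_r\cap\{x'\ge1\}}x'y'r'^{-4}\,dz'\ge2c_1\log r$ for $r\ge3$. Fix a small absolute constant $\delta$, and take $K$ large. Write $\|\omega\|_*=\frac4\pi\int_Q|\omega|\,xy\,r^{-4}\,dz$. We call $(\nu,\omega)$ \emph{admissible} if $\nu\in I$, the function $\omega\in C^\infty(\overline\HH)$ is odd in $x$, and
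\begin{enumerate}
\item[(A1)] $|\omega|\le Mm$;
\item[(A2)] $|\omega-W(x)|\le\delta r$ in $Q$ for some $W\in\cW$;
\item[(A3)] $b(r)\ge c_1\min(\log r,\ell^4)$ for $r\ge3$, and $\|\omega\|_*\le L(\nu)$;
\item[(A4)] $|\nabla u-b(r)\diag(1,-1)|\le\ell^2m$.
\end{enumerate}
These conditions are convex, and closed under local $C^\infty$ convergence. Let $R_*=\exp(\ell^4)$, and let $\chi$ be a radial cutoff at scale $R_*$, equal to one for $r\le R_*$ and zero for $r\ge2R_*$. Then $\omega=\chi\tanh x$ is admissible, by Lemma~\ref{key} with $V=z$.

Given an admissible pair, define $V$ by \eqref{Va}, and put $\lambda_1=V_1/x$, $\lambda_2=V_2/y$, $\lambda(x)=\lambda_1(x,0)$. By \eqref{wallbounds}, $|\lambda-\lambda_W|\le C_0\delta x$ and $\lambda\ge b(x)-CM$. We use the first bound for $x\le\delta^{-1/2}$, and the second together with (A3) beyond. This gives $\lambda\ge8$ on $[X,\infty)$, so Lemma~\ref{oned} applies. Integrating (A4) from the axes, we get
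\begin{equation}\label{lambdas}
\lambda_1=1+b(r)+O(\ell^2m),\qquad\lambda_2=2L-1-b(r)+O(\ell^2m),\qquad|\lambda_1-\lambda(x)|\le\ell^2y/x .
\end{equation}
In particular $L/2\le\lambda_2\le3L$. Considering $y\le x/\ell^3$ and $y\ge x/\ell^3$ separately, we find
\begin{equation}\label{out}
r^2/2\le V\cdot z\le3Lr^2,\qquad|\nabla V|\le3L .
\end{equation}
So every trajectory of $V$ emanates from the origin, where $\nabla V=\diag(1,2L-1)$. There are unique smooth solutions of
\[
V\cdot\nabla a=a,\quad a=x+O(r^2),\qquad\qquad V\cdot\nabla\hat\omega+\nu\hat\omega=F:=(1+\nu)\partial_x\rho .
\]
Indeed, their Taylor series at the origin are determined recursively, and the flat remainders are found by integrating along backward trajectories. Both functions are odd in $x$, and $a>0$ in $Q$.

\begin{lemma}\label{output}
The following estimates hold in $Q$.

\textup{(a)} For $r\le R_*$ we have $0\le\hat\omega\le2M_0m$ and $|\nabla\rho|\le Cm$. In this region, $\hat\omega\ge c_0$ if $x\ge1$, and $\left|\hat\omega-\int_0^xp_\lambda\right|\le\delta x/2$ if $x\le2M/\delta$.

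\textup{(b)} For $r\ge R_*$, let $t$ be the time since the trajectory through $z$ crossed $r=R_*$, and let $\hat\omega_{\rm in}$ be the value of $\hat\omega$ at the crossing. Then
\[
|\nabla\rho|\le Ce^{-\ell^3t},\qquad|\hat\omega|\le Me^{-\nu t},\qquad\hat\omega\ge e^{-\nu t}(\hat\omega_{\rm in}-K^{-10}).
\]
\end{lemma}

\begin{proof}
A dot denotes the derivative along trajectories of $V$.

1. The sign of the buoyancy. Differentiating $\dot a=a$, we find for $q=a_y/a_x$
\[
\dot q=-\partial_yV_1-(\partial_yV_2-\partial_xV_1)q+(\partial_xV_2)q^2,\qquad(\log a_x)\dot{}=-\partial_xu_1-q\,\partial_xu_2 .
\]
Where $b\le L/4$, both $\partial_yV_2-\partial_xV_1$ and $\lambda_2-\lambda_1$ are at least $L$, while the off-diagonal entries of $\nabla V$ are at most $\ell^2$. Since $q=0$ at the origin, we conclude that
\begin{equation}\label{cone}
|q|\le2\ell^2/L,\qquad a_x>0,\qquad F\ge0
\end{equation}
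as long as $b\le L/4$ along the trajectory. By (A1), $|b(r)|\le CM(m+\log^+r)$. So \eqref{cone} holds for $r\le R_*$, and in this region $|\nabla u|\le\ell^5m$.

2. The wall. Here $F=(1+\nu)a^2/(x\lambda)\le Cm$ and
\[
\hat\omega(x,0)=(1+\nu)\,a(x,0)^{-\nu}\int_0^xa^\nu p_\lambda\,ds .
\]
This is at most $(1+\nu)M_0m$, and it equals $(1+o(1))\int_0^xp_\lambda$ for $x\le2M/\delta$. The bound $\lambda\ge\max(8,c_1\log x-CM)$ on $[X,R_*]$ gives $\nu\log a\le C\nu\log\ell=o(1)$ there. Hence $\hat\omega(x,0)\ge(\frac32-o(1))c_0$ for $1\le x\le R_*$.

Part (a) will follow once we show that, for $r\le R_*$,
\begin{equation}\label{columnar}
\hat\omega(x,y)=\hat\omega(x,0)+o(1)\min(x,1),\qquad F\le C\min(x,1).
\end{equation}

3. The layer $y\le x/L^2$. By \eqref{lambdas} and \eqref{cone}, in this layer $V_1$ and $V_1+qV_2$ both equal $(1+o(1))x\lambda(x)$. As $a=a_x(V_1+qV_2)$, we get $|\partial_y\log a|\le C/x$. Thus $a$, $a_x$, $V_1$ and $F$ differ from their values at $(x,0)$ by factors $1+o(1)$. The ratio $y/x$ increases along trajectories, so the layer is backward invariant. Integrating $(a^\nu\hat\omega)\dot{}=a^\nu F$ with $x$ as the parameter proves \eqref{columnar} in the layer.

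4. Above the layer. Suppose the trajectory leaves the layer at $x=x_e$. From then on $r\le2L^2y$ and $\dot y\ge Ly/2$. So, until it reaches $r=R_*$,
\[
\int\ell^5m\,dt\le\frac{2\ell^5}L\int_0^{R_*}\min(2L^2y,1)\frac{dy}y=o(1).
\]
During this phase $a_x$, $a/x$ and $xe^{-t}$ therefore change by factors $1+o(1)$. Its duration is at most $\frac2L\log(R_*L^2/x_e)$.

If $x_e\ge1/K$, the duration is $o(1)$. Then $x$ and $F$ change by factors $1+o(1)$, and $\hat\omega$ changes by $o(1)\min(x,1)$. Since $|x\partial_x\hat\omega(x,0)|\le C\min(x,1)$, we obtain \eqref{columnar}.

If $x_e<1/K$, then $x=o(1)$, and $\int\ell^5m\,dt=o(1)$ over the entire past of the trajectory. Along it $F=(1+o(1))x$, and $xe^{-t}$ is constant up to a factor $1+o(1)$. Hence $\hat\omega=(1+o(1))x$, and the same is true of $\hat\omega(x,0)$. This completes the proof of \eqref{columnar}.

5. The region $r\ge R_*$. Here $c_1\ell^4\le b\le L$, so the symmetric part of $\nabla V$ is at least $\ell^3+2$. From $(\nabla\rho)\dot{}=(2-\nabla V^T)\nabla\rho$ we get the bound on $\nabla\rho$, and then the bound on $|\hat\omega|$. Since $\log r\le\ell^4+3Lt$, we have $b\le L/4$ for $t\le c_2$, where $c_2>0$ is absolute. So $F\ge0$ up to that time, by \eqref{cone}. The contribution of later times to $e^{\nu t}\hat\omega$ is at most $Ce^{-c_2\ell^3/2}\le K^{-10}$ in absolute value.
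\end{proof}

Because $t\ge(\log r-\ell^4)/(3L)$, part (b) gives a uniform power decay of $\hat\omega$. So $\hat b:=b(\infty)[\hat\omega]$ is finite, and the negative part of $\hat\omega$ in $Q$ satisfies
\begin{equation}\label{neg}
\|\hat\omega_-\|_*\le CK^{-10}L/\nu\le K^{-7}.
\end{equation}
We now define a map $(\nu,\omega)\mapsto(\tilde\nu,\tilde\omega)$. Let $\tilde\nu$ be the point of $I$ nearest to $\nu+\hat b-(L-1)$. Let
\[
\tilde\omega=(\chi+\theta(1-\chi))\,\hat\omega,
\]
where $\theta$ is the largest number in $[0,1]$ with $\|\tilde\omega\|_*\le L(\tilde\nu)$. Such a number exists, since $\|\chi\hat\omega\|_*\le C\ell^4$.

The pair $(\tilde\nu,\tilde\omega)$ is admissible. Conditions (A1) and (A3) follow from Lemma~\ref{output} and \eqref{neg}. Condition (A2) holds with the function $W^*$ of Lemma~\ref{oned}: use Lemma~\ref{output}(a) for $r\le2M/\delta$, and $|\tilde\omega-W^*|\le2M$ otherwise. Finally $|V\cdot\nabla\tilde\omega|\le CLm$, so Lemma~\ref{key} gives (A4) with $C\ell$ in place of $\ell^2$.

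Compactness comes from the next lemma. Its proof uses only that the flow is outgoing and that the coupling coefficients vanish at the origin.

\begin{lemma}\label{smooth}
For each $k\ge k_0(K)$ there are $N$ and $M_k$, depending on $k$ and $K$, such that the seminorm $\cN_k(f)^2=\int_\HH(1+r)^{-2N}(1+Nm)|\nabla^kf|^2$ satisfies, for all admissible pairs,
\[
\cN_k(\tilde\omega)+\cN_k(\hat\omega)+\cN_k(\nabla\rho)\le\tfrac12\cN_k(\omega)+\tfrac12M_k .
\]
\end{lemma}

\begin{proof}
Let $f=(\hat\omega,\nabla\rho)$, $w=(1+r)^{-N}$ and $\mathfrak d=1+Nm$. Apply $\nabla^k$ to the equation for $\hat\omega$, and $\nabla^{k+1}$ to $V\cdot\nabla\rho=2\rho$. Test with $w^2\nabla^kf$ on a large half-disk. The boundary term has a favorable sign by \eqref{out}. The linear part of $V$ gives a damping of at least $k$, and the weight gives $-V\cdot\nabla\log w\ge Nm/4$. The divergence of $V$ and the terms of order zero cost at most $L+4$. So for large $k$ the total damping is at least $\mathfrak d/4$.

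It remains to bound the commutators, which are sums of products $\nabla^j(\nabla u)\nabla^{k-j}f$, $0\le j\le k$. Tile the half-plane by polar boxes $E$ of diameter comparable to $(1+r)/N$. On each box $w$ and $\mathfrak d$ are constant up to absolute factors, and $|\nabla u|+|f|\le C_K\mathfrak d/N$ by (A4) and Lemma~\ref{output}. The Gagliardo--Nirenberg inequality and local elliptic regularity bound the $L^2(E)$ norm of the commutators by
\[
C_{k,K}\frac{\mathfrak d}N\left(\|\nabla^kf\|_{L^2(E)}+\|\nabla^k\omega\|_{L^2(2E)}\right)+C_{k,K,N}(1+r),
\]
where $C_{k,K}$ does not depend on $N$. Summing over the boxes and letting the half-disk grow, we get $\cN_k(f)^2\le C_{k,K}N^{-1}\cN_k(\omega)^2+C_{k,K,N}$ for large $N$. By interpolation, the same bound holds for $\tilde\omega$. Now take $N$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
1. A fixed point. Enlarge $M_k$ so that $\cN_k(\chi\tanh x)\le M_k$. The admissible pairs with $\cN_k(\omega)\le M_k$ for all $k\ge k_0$ form a nonempty compact convex subset of $I\times C^\infty(\overline\HH)$, and our map preserves it.

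The map is continuous. Indeed, $u$ depends continuously on $\omega$ by (A1). The functions $\rho$ and $\hat\omega$ range in a compact set, and they are the unique smooth solutions of their equations with $\rho=x^2/2+O(r^3)$. The numbers $\hat b$ and $\theta$ are continuous because of the uniform decay of $\hat\omega$. The Schauder--Tychonoff theorem gives a fixed point $(\nu,\omega)$. We claim that $\hat b=L-1$ there.

2. Suppose that $\hat b<L-1$. Then $\nu=K^{-2/3}$ and $L\le2K^{1/3}$. Consider the trajectory through $(2,2)$. By step 4 of Lemma~\ref{output}, it crosses $r=R_*$ with $x\ge1$. During the following time $c_2$, the quantity $\log(y/x)$ grows by at least $c_2L$. Afterwards it can decrease at a rate of at most $C\ell^2$, by \eqref{lambdas} and $b\le L$. Since $\dot y\ge Ly/2$, the trajectory reaches $\log r=L\ell$ within time $2\ell$, and it stays above the diagonal until then.

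Consequently all points with $y\le x$ and $\ell^4\le\log r\le L\ell$ lie on trajectories which crossed $r=R_*$ with $x\ge1$. For them $\hat\omega_{\rm in}\ge c_0$ and $t\le L\ell/\ell^3$, so $\nu t\le1$ and $\hat\omega\ge c$. With \eqref{neg}, this gives $\hat b\ge cL\ell-1>L$, a contradiction.

3. Suppose that $\hat b>L-1$. Then $\nu=\ell^{-1/2}$ and $\|\omega\|_*\ge L-1$. For $s\ge\ell^4$ put
\[
\mathcal B(s)=\ell^3+\|\omega1_{\{r\le e^s\}}\|_*,\qquad t_*(s)=\int_{\ell^4}^s\frac{ds'}{\mathcal B(s')},\qquad Z=\frac xr\,e^{\nu t_*(\log r)} .
\]
As long as $\mathcal B\le L/4$, we have $\lambda_1\le\mathcal B$ and $\lambda_1\le\dot r/r$. Therefore
\[
(\log Z)\dot{}=\lambda_1-(1-\nu/\mathcal B)\,\dot r/r\le\nu .
\]
So $Z\le e^{\nu t}$, and Lemma~\ref{output}(b) gives $|\omega|\le Me^{-\nu t_*}r/x$. Integrating over the angle, we obtain $(\log\mathcal B)'\le2Me^{-\nu t_*}t_*'$. Hence $\mathcal B\le\ell^5e^{2M\sqrt\ell}<L/4$. Thus $\mathcal B$ never reaches $L/4$, again a contradiction.

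4. So $\hat b=L-1$. By \eqref{neg}, $\|\hat\omega\|_*\le L$, whence $\theta=1$ and $\omega=\hat\omega$. We have solved \eqref{Va}, \eqref{omeq}. Through \eqref{dictionary} this gives all claims of the theorem except \eqref{decay}.

5. Decay. Constants may now depend on $K$. Lemma~\ref{output}(b) and Lemma~\ref{key} with $\alpha=\nu/(3L)$ give $\nabla\cU\omega=O(r^{-\alpha})$. Along trajectories, therefore, $r\asymp e^{Lt}$ and $\nabla\cU\omega$ is integrable in time. It follows that $|\nabla\rho|\le Cr^{2/L-1}$ and $|\omega|\le Cr^{-\nu/L}$.

For higher derivatives, repeat the energy estimate of Lemma~\ref{smooth} outside a large ball, with dyadic half-annuli as boxes. Use the weights
\[
r^{k-1+\nu/L-\varepsilon'}\ \text{ for }\nabla^k\omega,\qquad r^{k-2/L-\varepsilon'}\ \text{ for }\nabla^{k+1}\rho,
\]
both multiplied by $(1+r/R)^{-N}$. The last factor makes the integrals finite by Lemma~\ref{smooth}, and only adds damping. The field $Lz$ now gives a damping $L\varepsilon'$ in both equations. By the bounds just proved, all other terms of top order carry a factor $O(r^{-\alpha})$, and the terms of lower order are summable. Letting $R\to\infty$ and using interpolation, Sobolev's inequality and \eqref{BS}, we obtain \eqref{decay}.
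\end{proof}

\section{Finite time blow up}\label{blowup}

Fix an integer $K\ge K_0$ and the corresponding profile, and write $V=\Lambda z+U$. From now on constants may depend on $K$ and $D$. Set
\[
\epsilon=\frac1{4(K+2)},\qquad\sigma=\frac{1-\epsilon}\Lambda,\qquad X_k=S_k^{-\sigma}\times S_{k+1}^{(\kappa+\epsilon)/\Lambda}.
\]
By \eqref{decay}, $(\Omega,\Theta)\in X_k$ for all $k$. No symmetry is imposed on elements of $X_k$. In the time variable $s=-\log\tau$, the linearization of \eqref{bouss} about the profile, in the frame of a wall particle, is
\[
\cL f=-V\cdot\nabla f+\big(-f_1+\partial_xf_2-\cU f_1\cdot\nabla\Omega,\ \ \kappa f_2-\cU f_1\cdot\nabla\Theta\big).
\]
Let $|f|_-$ be the norm of $S_{k-1}^{-\sigma/2}\times S_k^{(\kappa+\epsilon)/\Lambda+\sigma/2}$. The space $X_k$ embeds compactly in this one, and $|f|_-\le C\|f\|_{X_{k-1}}$.

\begin{lemma}\label{linear}
For every large $k$ there is an equivalent weighted Sobolev inner product on $X_k$ in which
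\begin{equation}\label{garding}
\langle\cL f,f\rangle\le-\tfrac\epsilon2\|f\|^2+C|f|_-^2 .
\end{equation}
The operator $\cL$ generates a strongly continuous semigroup on $X_k$ with essential growth bound at most $-\epsilon/2$.
\end{lemma}

\begin{proof}
Let $\mathfrak m=\min(r,r^{-\sigma/2})$, and let $\phi$ be the bounded function $\int_0^r\mathfrak m(r')\,dr'/r'$. We multiply the weights of the top derivatives $\nabla^kf_1$, $\nabla^{k+1}f_2$ by $e^{-N\phi}$, and call the results $w_1$, $w_2$.

Integrate by parts in $\langle\cL f,f\rangle$. At infinity, the field $\Lambda z$ and the diagonal terms $-f_1$, $\kappa f_2$ give every derivative the damping $\epsilon$. Near the origin, \eqref{outgoing} gives the top derivatives a damping of at least $k\kappa/2-\Lambda-\kappa$. In both regions the error is $O_k(\mathfrak m)$. The new factor adds $NV\cdot\nabla\phi\ge N\mathfrak m/2$. So, if we take first $k$ and then $N$ large, the top order damping is at least $\epsilon+3\cdot1_{\{r\le1\}}+N\mathfrak m/4$.

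There are two coupling terms of top order. The term $\partial_xf_2$ is absorbed, because $w_1/w_2\le1_{\{r\le1\}}+\mathfrak m$. For the term $\nabla^{k+1}\cU f_1\cdot\nabla\Theta$ we use $w_2|\nabla\Theta|\le C\mathfrak mw_1$, which holds since $\nabla\Theta(0)=0$. On the boxes of Lemma~\ref{smooth}, local elliptic regularity bounds $\nabla^{k+1}\cU f_1$ by $\nabla^kf_1$, with a constant independent of $N$, plus lower order terms. So this term is absorbed as well when $N$ is large.

Every remaining term has a factor of lower order and a coefficient which gains $\jz^{-\sigma/2}$, by \eqref{decay}. By \eqref{BS}, these terms are at most $C\|f\||f|_-$. This proves \eqref{garding}.

The operator $\cL$ is a bounded perturbation of $-V\cdot\nabla$, so it is a generator, with core $C_c^\infty(\overline\HH)$. By \eqref{garding}, $\cL+\epsilon/2$ is the sum of a dissipative operator and a compact one. Compact perturbations do not change the essential growth bound \cite[Section IV.2]{EN}.
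\end{proof}

Fix $k\ge K+6$ so that Lemma~\ref{linear} holds for $k$ and $k-1$. In $X_{k-1}$, the spectrum of $\cL$ in $\{\operatorname{Re}\zeta\ge-\epsilon/4\}$ consists of finitely many eigenvalues of finite multiplicity \cite[Theorem V.3.1]{EN}. Choose $0<\eta<\epsilon/(4\Lambda)$ so that none has real part $-\eta$. Let $\Pi$ be the real spectral projection for those with real part greater than $-\eta$. There are $\eta'<\eta<\eta''$ and a Euclidean norm on the range of $\Pi$ such that
\begin{equation}\label{split}
\|e^{s\cL}(1-\Pi)\|_{X_{k-1}\to X_{k-1}}\le Ce^{-\eta''s},\qquad\langle\cL\Pi f,\Pi f\rangle\ge-\eta'|\Pi f|^2 .
\end{equation}
By density, there is a linear map $\iota$ from the range of $\Pi$ into $C_c^\infty(\overline\HH)^2$ with $\Pi\iota c=c$.

We turn to the motion of the hyperbolic point. Our solutions of \eqref{hel} will have $\omega$ and $\Gamma$ supported in $B_{2d}$. Let $x_*(t)\in B_d$ be a wall trajectory, identified with its first coordinate, and put
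\[
p_j=x_*^{(j)}(t),\qquad\tilde v=v-v(x_*),\qquad R=(|x-x_*|^2+\tau^{2\Lambda})^{1/2}.
\]
Let $\cS_k^\gamma$ be defined like $S_k^\gamma$, on $D$ and with $R$ in place of $\jz$. For functions supported in $B_{4d}$, its norm is $\tau^{-\Lambda\gamma}\|h(x_*+\tau^\Lambda\cdot)\|_{S_k^\gamma}$. The Green function of $\dv(A\nabla)$ has first and second derivatives bounded by $C|x-x'|^{-1}$ and $C|x-x'|^{-2}$. So the proof of \eqref{BS} gives, uniformly in $\tau$ and $x_*$,
\begin{equation}\label{BSD}
|v(x_*)|+\|\tilde v\|_{\cS_{j+1}^{1-\gamma}}\le C\|\omega\|_{\cS_j^{-\gamma}},\qquad0<\gamma<1,\quad j\ge2 .
\end{equation}

Let $\chi$ now be a cutoff equal to one on $B_{3d}$ and supported in $B_{4d}$, and let $\fD=\partial_t+p_1\chi\partial_1$. Then
\begin{equation}\label{moving}
\fD\omega=-\tilde v\cdot\nabla\omega+\tilde v\cdot\nabla(\beta\Gamma)+p_1\partial_1(\beta\Gamma)+\Gamma\{\Gamma,H\},\qquad\fD\Gamma=-\tilde v\cdot\nabla\Gamma .
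\end{equation}
Put $\omega_i=\fD^i\omega$, $\Gamma_i=\fD^i\Gamma$ and $\psi_i=\fD^i\psi$. The function $\psi_i$ vanishes on $\partial D$. Moreover, $\dv(A\nabla\psi_i)-\omega_i$ is a combination of first and second derivatives of the $\psi_l$ with $l<i$, whose coefficients are smooth in $x$ and polynomial in $p_1,\dots,p_i$. Together with Leibniz' rule in \eqref{moving}, this determines all these functions recursively, and
\[
p_{i+1}=\partial_2\psi_i(x_*)=:J_{i+1}(\omega,\Gamma;p_0,\dots,p_i).
\]
In the recursion we use $\fD^i\tilde v=\nabla^\perp\psi_i-\nabla^\perp\psi_i(x_*)$ and treat the $p_j$ as independent parameters. Then $J_j$ is a polynomial of degree at most $j$ in $(\omega,\Gamma)$. If some numbers $p_j$ satisfy $p_j=J_j$ for $1\le j\le K+1$, then by induction they are the derivatives of the trajectory through $p_0$.

\begin{lemma}\label{jets}
Let $\gamma=(1+\epsilon)/\Lambda$ and $Y=\cS_k^{-\gamma}\times\cS_{k+1}^{(\kappa-\epsilon)/\Lambda}$. If $|p_j|\le C\tau^{K+1-j}$ for $0\le j\le K+1$, then the homogeneous parts of $J_1,\dots,J_{K+2}$ are given by multilinear forms on $Y$ which are bounded uniformly in $\tau$.
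\end{lemma}

\begin{proof}
We show by induction on $i\le K+1$ that, with multilinear bounds,
\[
\omega_i\in\cS_{k-i}^{-(i+1)\gamma},\qquad\Gamma_i\in\cS_{k+1-i}^{(\kappa-\epsilon)/\Lambda-i\gamma},\qquad\fD^i\tilde v\in\cS_{k+1-i}^{1-(i+1)\gamma}.
\]
Since $(K+2)\gamma<1$, the third bound and the bound on $J_{i+1}$ follow from the first by \eqref{BSD}.

In the $i$-th derivative of \eqref{moving}, $i\le K$, the terms containing $\tilde v$ have the required order by the product rule. For the gravity term we use $\tau\le R^{1/\Lambda}$. The term $p_{l+1}\nabla\Gamma_{i-l}$ then has order
\[
\frac{K-l}\Lambda-\frac{K+2+\epsilon}\Lambda-(i-l)\gamma\ge-(i+2)\gamma .
\]
Derivatives falling on $\beta$ only improve this. The last term of \eqref{moving} is treated in the same way, since $\fD^l\nabla H=O(R^{(K+1-l)/\Lambda})$ by \eqref{coef}.
\end{proof}

The next lemma says that a smooth flow without swirl can steer a wall particle as we need.

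\begin{lemma}\label{steer}
There are $g>0$ and an affine family $\omega^{\mathbf a}\in C_c^\infty(D\cap B_d)$, $\mathbf a\in\R^{K+1}$, such that
\[
\mathbf a\mapsto\big(J_j(\omega^{\mathbf a},0;0,\dots,0)\big)_{j=1}^{K+1}
\]
is a local diffeomorphism at $\mathbf a=0$, with value $(0,\dots,0,(-1)^KgK!/2)$ there.
\end{lemma}

\begin{proof}
Consider first $D=\HH$ and $A=I$. The recursion becomes
\[
\omega_{i+1}=-\sum_l\binom il\,\cU\omega_l\cdot\nabla\omega_{i-l},\qquad J_{i+1}=-\frac1\pi\int_\HH\frac y{r^2}\,\omega_i\,dz .
\]
Take a nonzero $\omega^\circ\in C_c^\infty(\HH)$ which is odd in $x$ and nonnegative in $Q$. All $\omega_i^\circ$ are odd, so all $J_j$ vanish at $\omega^\circ$. Also $\nabla\cU\omega_l^\circ(0)=\alpha_l\diag(1,-1)$, with $\alpha_0\ne0$.

Linearize at $\omega^\circ$ in the direction $\varrho^{-1}\phi(\cdot/\varrho)$, where $\phi\in C_c^\infty(\HH)$, and let $\varrho\to0$. The variation of $\omega_i$ has two parts. The part near the origin converges, after rescaling, to $q_i(Z)\phi$. Here $Z=x\partial_x-y\partial_y$, and $q_i$ is a polynomial with leading term $(-\alpha_0Z)^i$. Its contribution to $dJ_{i+1}$ tends to
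\[
j_i(\phi)=-\frac1\pi\int\frac y{r^2}\,q_i(Z)\phi\,dz .
\]
On the support of $\omega^\circ$, the operator $\cU$ applied to this part converges to the constant $(-j_i(\phi),0)$. So the other part, which lives on that support, contributes a linear combination of the $j_l(\phi)$ with $l<i$.

The rational function $Z^i(y/r^2)$ has a pole of exact order $i+1$ along the complex lines $x^2+y^2=0$. Hence $j_0,\dots,j_K$ are linearly independent, and so are $dJ_1,\dots,dJ_{K+1}$. This gives an affine family through $\omega^\circ$ on which $(J_1,\dots,J_{K+1})$ has a nondegenerate zero.

For general $D$, replace each $\omega$ in this family by $\omega(\cdot/\varrho)$. As $\varrho\to0$, the rescaled domain and coefficients converge to $\HH$ and $I$. So the polynomials $\varrho^{-1}J_j$ converge to those just considered, and for small $\varrho$ they still have a nondegenerate zero. All nearby values are attained nondegenerately. It remains to take $g$ small and shift $\mathbf a$.
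\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
We take $T$ small and start at $t=0$, that is, at $\tau=T$. The target trajectory is $\bar x=-g\tau^{K+1}/(2K+2)$, for which $2\dot{\bar x}=g\tau^K$. Extending $\omega$ and $\Gamma$ by zero, define $f=(f_1,f_2)$ and $P=(P_0,\dots,P_{K+1})$ by
\[
(\Omega,\Theta)+f=(\tau\omega,\ g\tau^{-\kappa}\Gamma)(x_*+\tau^\Lambda z,t),\qquad P_j=\tau^{j-K-3/2}(x_*-\bar x)^{(j)} .
\]
Then
\begin{equation}\label{Peq}
\partial_sP_j=(K+\tfrac32-j)P_j+P_{j+1}\quad(j\le K),\qquad\partial_sP_{K+1}=\tfrac12P_{K+1}+\tau^{1/2}x_*^{(K+2)} .
\end{equation}
The matrix of this system has positive eigenvalues. Choose a Euclidean norm $|P|$ in which it is positive definite.

1. Initial data. The parameters are $c$ in the range of $\Pi$, with $|c|\le2$, and $P^0$ with $|P^0|\le1$. The requirement $P=P^0$ at $t=0$ fixes numbers $p_j=O(T^{K+1-j})$, $0\le j\le K+1$. We start $x_*$ at $p_0$. Let $\chi_0$ be a cutoff equal to one on $B_1$ and supported in $B_2$. The data are the sum of $(\omega^{\mathbf a},0)$ and of the pair whose rescaled form is
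\[
\chi_0(Tz)\,(\Omega,\Theta)+T^\eta\iota c .
\]
This pair is smooth, bounded in $X_k$, and supported where $R\le3T^{\Lambda-1}$. Its norm in $Y$ is therefore at most $CT^{\epsilon-2\epsilon/\Lambda}$.

By Lemma~\ref{jets}, the polynomial map $\mathbf a\mapsto(J_1,\dots,J_{K+1})$ converges as $T\to0$ to the map of Lemma~\ref{steer}, uniformly in the parameters. Also $(p_1,\dots,p_{K+1})$ converges to the value in that lemma. So there is a small $\mathbf a$, continuous in $(c,P^0)$, for which $J_j=p_j$ for $1\le j\le K+1$. With this choice, $P=P^0$ at $t=0$.

The rescaled $\omega^{\mathbf a}$ is $O(T^\epsilon)$ in $X_k$. By \eqref{decay}, the discarded tail of the profile is $O(T^{\epsilon/(2\Lambda)})$. Hence, at $t=0$,
\begin{equation}\label{initial}
f=T^\eta(\iota c+o(1))\quad\text{in }X_k .
\end{equation}

2. The error terms. Suppose that on some time interval $\|f\|_{X_k}\le1$, $|P|\le1$, and the supports lie in $B_{2d}$. Then
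\begin{equation}\label{physical}
\|\omega\|_{\cS_k^{-\sigma}}+\|\Gamma\|_{\cS_{k+1}^{(\kappa+\epsilon)/\Lambda}}\le C\tau^{-\epsilon},\qquad x_*=O(\tau^{K+1}),\qquad2\dot x_*=g\tau^K+O(\tau^{K+1/2}).
\end{equation}
By \eqref{BSD}, $|v|\le C\tau^{-\epsilon}$, so for small $T$ the supports stay in $B_{3d/2}$. By Lemma~\ref{jets},
\begin{equation}\label{topjet}
|x_*^{(K+2)}|\le C\tau^{-\epsilon(K+2)}=C\tau^{-1/4}.
\end{equation}

To compare the two Biot--Savart laws, write $\Delta[\chi(\psi-\dot x_*x_2)]=\omega+h$. On $B_{3d}$, the field $\tilde v$ equals $\cU(\omega+h)$, with $\cU$ centered at $x_*$. Since $A-I=O(|x_*|+R)$, \eqref{BSD} gives $\|h\|_{\cS_k^{-\sigma/2}}\le C\tau^{-\epsilon}$. So the rescaled velocity is $U+\cU f_1+\mathcal E$, where $\mathcal E$ is tangent to the wall and
\[
\|\mathcal E\|_{S_{k+1}^{1-\sigma/2}}\le C\tau^{1-\Lambda\sigma/2-\epsilon}\le C\tau^{1/4}.
\]

The source terms in \eqref{moving} differ from $g\tau^K\partial_1\Gamma$ by
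\[
\tilde v\cdot\nabla(\beta\Gamma)+(\beta\dot x_*-g\tau^K)\partial_1\Gamma+\dot x_*\Gamma\partial_1\beta+\Gamma\{\Gamma,H\}.
\]
Note that $\nabla\Gamma$ has order $-\sigma-(K+1)/\Lambda$. By \eqref{coef} and \eqref{physical}, its coefficients in the second and fourth terms are $O(\tau^{K+1/2}+R)$ and $O(\tau^{-\epsilon}(\tau^{K+1}+R))$. Using $R^{-(K+1)/\Lambda}\le\tau^{-K-1}$, we see that the whole expression is $O(\tau^{-1/2-2\epsilon})$ in $\cS_k^{-\sigma}$. Rescaling multiplies this norm by $\tau^{1+\epsilon}$.

Altogether, after including $\mathcal E\cdot\nabla(\Omega,\Theta)$ in the remainder,
\begin{equation}\label{feq}
\partial_sf=\cL f-(\cU f_1+\mathcal E)\cdot\nabla f+\mathcal R,\qquad\|\mathcal R\|_{X_k}\le C\tau^{1/4}.
\end{equation}

3. A priori bound. We claim that there is $C_*$ such that, for small $T$,
\begin{equation}\label{apriori}
\|f\|_{X_k}\le C_*\tau^\eta\quad\text{as long as}\quad|\Pi f|\le\tau^\eta\ \text{ and }\ |P|\le1 .
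\end{equation}
Assume this bound with $2C_*$. For small $T$, the last two terms of \eqref{feq} are then at most $\tau^{3\eta/2}$ in $X_{k-1}$. Duhamel's formula, \eqref{split} and \eqref{initial} give $\|f\|_{X_{k-1}}\le C\tau^\eta$, with $C$ independent of $C_*$.

The field $\cU f_1+\mathcal E$ is tangent to the wall and small in $S_{k+1}^1$. By the usual commutator estimate, its contribution to the $X_k$ energy is $o(1)\|f\|^2$. So \eqref{garding} yields
\[
\partial_s\|f\|^2\le-\tfrac\epsilon2\|f\|^2+C\tau^{2\eta}.
\]
As $2\eta<\epsilon/2$, this proves \eqref{apriori} for a suitable $C_*$. In particular the solution remains smooth while the two conditions in \eqref{apriori} hold and $t<T$.

4. Choice of the parameters. Let $\Xi=(\tau^{-\eta}\Pi f,P)$, and let $|\Xi|$ be the larger of the norms of its two components. Suppose that for every $(c,P^0)$ there is a first time in $[0,T)$ at which $|\Xi|\ge1$.

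When $|\Xi|=1$, each component of norm one has strictly increasing norm. For the first component this follows from \eqref{split} and step 3, and for the second from \eqref{Peq} and \eqref{topjet}. Hence the first time, and the value of $\Xi$ at that time, depend continuously on the parameters.

We obtain a continuous map from $\{|c|\le2\}\times\{|P^0|\le1\}$ which omits zero. On the boundary of this set the first time is $t=0$, and by \eqref{initial} the map equals $(c+o(1),P^0)$ there. This contradicts Brouwer's theorem. So for some parameters $|\Xi|<1$, and \eqref{apriori} holds, on all of $[0,T)$.

5. Conclusion. For this solution $f\to0$ in $X_k$, which gives (ii). Since $\Theta$ is not constant, the $C^\alpha$ seminorm of $\Gamma$ is at least a constant multiple of $\tau^{\kappa-\alpha\Lambda}$. As $\Gamma$ is a component of $\mathbf u$, we get (iii).

By \eqref{twoform},
\[
|\curl\mathbf u|=(1+O(|x|))|\nabla\Gamma|+O(|\omega|+|\Gamma|).
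\]
Here $\omega=O(\tau^{-1})$, $\Gamma$ is bounded, and $\nabla\Theta$ decays at infinity. So $\tau^{K+2}\|\curl\mathbf u\|_{L^\infty}\to\|\nabla\Theta\|_{L^\infty}/g$.

Finally, $v=O(\tau^{-\epsilon})$ everywhere. Outside any neighborhood of the origin, $\nabla v$ and $\nabla\Gamma$ are also $O(\tau^{-\epsilon})$, by \eqref{physical}. These bounds are integrable in time. Integrating the equations for $\nabla\Gamma$ and $\omega$ along trajectories shows that both remain bounded there. This completes the proof of (i).
\end{proof}

\end{document}
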